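\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\RE}{Re}

\title[Trigonometric polynomials with very few real roots]{Random trigonometric polynomials with very few real roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_n$ be the number of roots in a period of $\sum_{k=1}^n(A_k\cos(kt)+B_k\sin(kt))$, where the coefficients are independent and identically distributed. We determine the extreme lower tail of $N_n$. For random signs and every $\theta\in(0,1)$ we prove that
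$$
\Prob(N_n\le n^\theta)=4^{-n}\exp\bigl(n^{\theta+o(1)}\bigr).
$$
For any non-degenerate bounded law, the probability of having $o(n)$ roots is $(p_*+o(1))^{2n}$, where $p_*$ is the mass of the largest atom. We also show that there are $\exp(d^{\theta+o(1)})$ reciprocal Littlewood polynomials of degree $d$ with at most $d^\theta$ roots on the unit circle. In particular, the least number of such roots is $d^{o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $A_k,B_k$, $k\in\N$, be independent identically distributed real random variables, and let $N_n$ be the number of roots in $[0,2\pi)$ of
$$
X_n(t):=\frac1{\sqrt n}\sum_{k=1}^n(A_k\cos(kt)+B_k\sin(kt)).
$$
Roots are always counted with multiplicity. Typically $N_n$ is close to $2n/\sqrt3$. We ask how much smaller it can be, and with what probability.

\begin{theorem}\label{thm:signs}
Suppose that $\Prob(A_1=1)=\Prob(A_1=-1)=1/2$. For every $\theta\in(0,1)$,
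$$
\Prob(N_n\le n^\theta)=4^{-n}\exp\bigl(n^{\theta+o(1)}\bigr)\qquad\text{as }n\to\infty.
$$
In particular, the smallest possible value of $N_n$ is $n^{o(1)}$.
\end{theorem}

For more general laws we find the exponential rate. It depends only on $p_*:=\max_{a\in\R}\Prob(A_1=a)$.

\begin{theorem}\label{thm:general}
Suppose that $A_1$ is not a.s.\ constant and that $\E\exp(\lambda A_1^2)<\infty$ for all $\lambda>0$. If $z_n=o(n)$ and $z_n\ge n^\theta$ for some $\theta>0$, then
$$
\lim_{n\to\infty}\Prob(N_n\le z_n)^{1/(2n)}=p_*.
$$
\end{theorem}

A \emph{reciprocal Littlewood polynomial} of degree $d$ is a polynomial $\sum_{j=0}^da_jz^j$ with $a_j=a_{d-j}\in\{-1,1\}$.

\begin{theorem}\label{thm:littlewood}
For every $\theta\in(0,1)$, the number of reciprocal Littlewood polynomials of degree $d$ with at most $d^\theta$ roots on the unit circle is $\exp(d^{\theta+o(1)})$ as $d\to\infty$.
\end{theorem}

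The relation $\E N_n\sim2n/\sqrt3$ goes back to Dunnage~\cite{Du} for Gaussian cosine polynomials. Flasche~\cite{Fl} proved it for all centered laws with unit variance, which includes random signs. The variance was found in~\cite{BCP} and~\cite{DNN}. Nguyen and Zeitouni~\cite{NZ} showed, for bounded coefficients among others, that deviations of order $n$ have exponentially small probability. Their bound does not identify the rate, nor does it tell which values of $N_n$ occur.

The second question is an old one. Littlewood~\cite[Problem 22]{Li} asked for the least number of roots of a sum of $n$ distinct cosines and suggested that it is close to $n$. Borwein, Erd\'elyi, Ferguson and Lockhart~\cite{BEFL} found sums with $O(n^{5/6}\log n)$ roots by subtracting a random polynomial of low degree from the Dirichlet kernel. Ju\v skevi\v cius and Sahasrabudhe~\cite{JS} and Konyagin~\cite{Ko} improved this to $O((n\log n)^{2/3})$, and by~\cite{JS} that random model gives nothing smaller on average. For lower bounds see~\cite{Sa}, \cite{Be2} and the references there. The corresponding minimum for reciprocal Littlewood polynomials was asked for by Borwein, Erd\'elyi and Littmann~\cite{BEL}, and Bedert~\cite{Be1} proved that it tends to infinity. We know of no published construction with coefficients $\pm1$ below the exponent $2/3$. Theorem~\ref{thm:littlewood} shows that the true exponent is $0$ and counts the examples at every power scale. We do not determine the order of growth of the minimum within $d^{o(1)}$.

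\subsection{Method of proof}
Write $\|x\|=\dist(x,\Z)$ and $f_G(x):=\sum_{k\in G}\cos(2\pi kx)$. As in~\cite{BEFL}, we start from a polynomial with constant coefficients, which is $O(1/\|x\|)$, and change the coefficients with index in a set $G$. The lower bounds in all three theorems come from the following result.

\begin{theorem}\label{thm:core}
Fix $\kappa\in(0,1/2)$ and $0<\eps\le\min(\kappa,1-2\kappa)/10$ with $1/\eps\in\N$. For all large $n$ there are a set of integers $G\subset[1,n^{1-\eps/2}]$ and a union $\mathcal E\subset\R/\Z$ of at most $n^{2\kappa+3\eps}$ closed intervals of length $1/n$ such that
$$
|f_G(x)|\ge n^\kappa+\frac{\log n}{2\|x\|}\qquad\text{for all }x\notin\mathcal E.
$$
\end{theorem}

Thus $f_G$ changes sign rarely, and each time almost by a jump. The argument has four steps.

\smallskip\noindent\textit{Step 1: Few roots force low entropy.} A polynomial with few sign changes has small $L^1$-norm, a principle also used in~\cite{Be2}. Maurey's empirical method~\cite{Pi} then gives the upper bounds.

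\smallskip\noindent\textit{Step 2: Dominate $1/\|x\|$.} With real coefficients in $[0,1]$ this is done by a step function. We round the coefficients along residue classes, so that the error is large only near a few new rational points. There it is dominated by a second sum of much lower degree, and so on. The procedure stops after about $1/\eps$ rounds.

\smallskip\noindent\textit{Step 3: Be large on most of the circle.} By the formula for Gauss sums, a step function built from the Jacobi symbol modulo $P$ has Fourier coefficients proportional to that symbol. We round them with thresholds read off from the Legendre symbols of the prime factors of $P$. The error then concentrates near the reducible fractions $a/P$, which are rare.

\smallskip\noindent\textit{Step 4: Remove the remaining small values.} We cover them by a step function with random signs and round its coefficients independently. The idea of repairing small values with a signed step function is due to Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba~\cite{BBMST}. Steps 2 and 3 make the set to be repaired so small or so regular that the last rounding error is negligible.

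\smallskip\noindent\textit{Notation.} Put $e(x):=e^{2\pi ix}$ and $J:=\log n$. The letter $C$ stands for positive constants, not always the same, which may depend on $\kappa$, $\eps$ and the law of $A_1$. We assume throughout that $n$ is large. For a finitely supported sequence $c$ on $\Z$ or $\Z+\frac12$ let $\TV(c):=\sum_k|c(k+1)-c(k)|$. Summation by parts gives
\begin{equation}\label{eq:abel}
\Bigl|\sum_kc(k)e(kx)\Bigr|\le\frac{\TV(c)}{4\|x\|}.
\end{equation}

\section{Estimates for polynomials with few roots}
In this section $f(x)=\sum_{|k|\le n}c_ke(kx)$ is real-valued and norms are taken on $[0,1]$.

\begin{lemma}\label{lem:L1}
Suppose that $f$ has at most $z$ roots in $[0,1)$, where $z\ge1$. For every $M\in\N$,
\begin{equation}\label{eq:L1}
\|f\|_1^2\le2\sum_{|k|\le M}|c_k|^2+\frac{2z}M\sum_k|c_k|^2.
\end{equation}
If $|c_k|\le1$ for all $k$, then $\|f\|_1\le CJ\sqrt z$.
\end{lemma}
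\begin{proof}
Let $s=\sgn f$. Then $\|f\|_1=\int fs\le\sum|c_k||\hat s(k)|$ and $\sum|\hat s(k)|^2\le1$. For $h=1/(4M)$ we have $\|s(\cdot+h)-s\|_2^2\le4zh$, and $|e(kh)-1|^2\ge2$ when $M<|k|\le2M$. Hence
$$
\sum_{M<|k|\le2M}|\hat s(k)|^2\le\frac z{2M},\qquad\sum_{|k|>M}|\hat s(k)|^2\le\frac zM.
$$
The Cauchy--Schwarz inequality gives~\eqref{eq:L1}. It also shows that each dyadic block contributes at most $\sqrt z$ to $\sum|\hat s(k)|$, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem:net}
For $r>0$ and $T\in\N$ there is a set $\mathcal N\subset\mathbb C^{2n+1}$ of at most $\binom{4n+2+T}{T}$ vectors with the following property. If $\|f\|_1\le r$ and $\eta>0$, then some $v\in\mathcal N$ satisfies
$$
\#\{k:|c_k-v_k|>\eta\}\le4(2n+1)\exp\Bigl(-\frac{T\eta^2}{100r^2}\Bigr).
$$
\end{lemma}
\begin{proof}
Let $M=2n+1$. We have $c_k=M^{-1}\sum_{j=1}^Mf(j/M)e(-kj/M)$, and Bernstein's inequality for the derivative gives
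$$
M^{-1}\sum_{j=1}^M|f(j/M)|\le\|f\|_1+M^{-1}\|f'\|_1\le5r.
$$
So $(c_k)$ is the mean of a random vector taking only the $4n+3$ values $0$ and $\pm5r(e(-kj/M))_k$. Let $\mathcal N$ consist of all averages of $T$ such values. For an average of $T$ independent copies, Hoeffding's inequality bounds the probability that a given coordinate is off by more than $\eta$ by $4\exp(-T\eta^2/(100r^2))$. Sum over the coordinates.
\end{proof}

\section{A cosine sum which is large near rational points}
From here to the end of Section~\ref{sec:repair}, $\kappa$ and $\eps$ are as in Theorem~\ref{thm:core}, and $\Lambda:=n^\eps$.

\subsection{Three standard estimates}
Fix a smooth even function $\varphi:\R\to[0,1]$ supported in $(-1,1)$ with $\varphi(0)=1$. For a periodic step function $s$ and $m\ge1$, let $s^{[m]}$ be obtained by multiplying the Fourier coefficient at frequency $k$ by $\varphi(k/m)$. Equivalently, $s^{[m]}$ is the convolution of $s$ on $\R$ with $m\hat\varphi(m\,\cdot)$.

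\begin{lemma}\label{lem:tools}
\textup{(a)} If $|s|\le n^3$ and $x$ is at distance at least $\Lambda/m$ from all jumps of $s$, then $|s^{[m]}(x)-s(x)|\le1$.

\textup{(b)} Let $g=\sum_kc_ke(kx)$, with real frequencies $|k|\le d$ and $\sum|c_k|\le n^3$. If $|g|\ge1$ at some point of a closed interval $I$, then $g$ has at most $C(d|I|+J)$ roots in $I$.

\textup{(c)} Let $S$ contain each $k\in\frac12\N\cap(0,n]$ independently with probability $\pi_k$. With probability at least $9/10$,
$$
\sup_x\Bigl|f_S(x)-\sum_k\pi_k\cos(2\pi kx)\Bigr|\le C\Bigl(J\sum_k\pi_k\Bigr)^{1/2}+CJ.
$$
\end{lemma}
\begin{proof}
Part (a) follows from the rapid decay of $\hat\varphi$. For (b), apply Jensen's formula to the disc of radius $2|I|$ around the given point, where $|g|\le n^3e^{4\pi d|I|}$. For (c), apply Bernstein's inequality for sums of independent variables at the points of a grid of mesh $n^{-3}$, and bound the derivative trivially.
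\end{proof}

\subsection{Rounding along residue classes}
\begin{lemma}\label{lem:block}
Let $1\le a\le J^C$, $1\le m\le n$, and $q:=\lceil a^6J^{15}\rceil$. There are a set of integers $F\subset[1,m]$ containing no multiple of $q$ and an even $1$-periodic step function $s$ with at most $J^C$ jumps per period such that, for all $y$,
\begin{equation}\label{eq:block}
|f_F(y)-s^{[m]}(y)|\le\frac2{\dist(y,q^{-1}\Z)},\qquad|s^{[m]}(y)|\le\frac{CaJ}{\|y\|}.
\end{equation}
Moreover, $|s^{[m]}(y)|\ge a/\|y\|-1$ if $y$ is at distance at least $\Lambda/m$ from all jumps of $s$.
\end{lemma}
\begin{proof}
\textit{The step function.} Put $M:=\lceil a^2J^4\rceil$. For $1\le j\le\lceil\log_2n\rceil$, cut $I_j:=[2^{-j-1},2^{-j}]$ into $M$ equal pieces and let $s=\pm a2^{j+1}$ on them, with independent random signs. Put $s=0$ on the rest of $[0,1/2]$ and extend evenly and periodically. Then $a/\|y\|\le|s(y)|\le2a/\|y\|$, except on an interval of length at most $1/n$ around each integer. Lemma~\ref{lem:tools}(a) gives the last assertion.

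For the second bound in~\eqref{eq:block}, split $\int s(y-v)m\hat\varphi(mv)\,dv$ at $|v|=\|y\|/2$. In the inner part $|s|\le4a/\|y\|$. In the outer part use $\int_0^1|s|\le CaJ$ and $|m\hat\varphi(mv)|\le Cm(1+m|v|)^{-2}$.

The cosine coefficients of $s$ are $\sigma(k)=\sum_j\sigma_j(k)$, where $\sigma_j(k)=4\int_{I_j}s(y)\cos(2\pi ky)\,dy$. Put $\mu_j(k):=\min(1,M2^j/k)$. One piece of $I_j$ contributes at most $4a\mu_j(k)/M$ to $\sigma_j(k)$. It contributes at most $C2^{-j}a\mu_j(k)/M$ to
$$
\sigma_j(k+1)-\sigma_j(k)=-8\int_{I_j}s(y)\sin(\pi y)\sin(\pi(2k+1)y)\,dy,
$$
by the second mean value theorem. By Hoeffding's inequality the signs can be fixed so that, for all $j$ and $0\le k\le n$,
$$
|\sigma_j(k)|\le CJ^{-3/2},\qquad|\sigma_j(k+1)-\sigma_j(k)|\le C2^{-j}J^{-3/2}\mu_j(k).
$$
Let $w(k):=\frac12+\varphi(k/m)\sigma(k)$ for $1\le k\le m$, and $w(k):=0$ otherwise. Since $\sum_{k\le n}\mu_j(k)\le CM2^jJ$, we get
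$$
0\le w\le1,\qquad\TV(w)\le CMJ^{1/2}\le V:=a^2J^5.
$$
Writing $\hat w(y):=\sum w(k)e(ky)$, we also have $|\RE\hat w(y)-s^{[m]}(y)|\le1/\|y\|$ by~\eqref{eq:abel}.

\textit{The rounding.} Let $w=w^+-w^-$ be the decomposition into positive and negative variation. For $1\le r<q$ take independent $U_r$, uniform on $[0,1)$, and put
$$
b_r(k):=\lfloor w^+(k)+U_r\rfloor-\lfloor w^-(k)+U_r\rfloor.
$$
Then $b_r(k)\in\{0,1\}$, $\E b_r(k)=w(k)$, $\TV(b_r)\le V+2$, and $b_r$ vanishes outside $[1,m]$. Let $F$ be the set of $k$ such that $k\equiv r\pmod q$ and $b_r(k)=1$ for some $r$. Then
$$
\sum_{k\in F}e(ky)=\hat w(y)-\frac1q\sum_{c=0}^{q-1}\hat w\Bigl(y-\frac cq\Bigr)+\frac1q\sum_{c=0}^{q-1}Z_c\Bigl(y-\frac cq\Bigr),
$$
where $Z_c:=\sum_{r=1}^{q-1}e(cr/q)(\hat b_r-\hat w)$. The summands of $(1-e(t))Z_c(t)$ are independent, centered and bounded by $2V+2$. Hoeffding's inequality on a grid of mesh $n^{-3}$ yields a choice of the $U_r$ with $|Z_c(t)|\le CV\sqrt{qJ}/\|t\|$ for all $c$ and $t$. Finally,
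$$
\sum_{c=0}^{q-1}\frac1{\|y-c/q\|}\le\frac{C\log q}{\dist(y,q^{-1}\Z)},
$$
and $V\sqrt{J/q}\,\log q\to0$ because $q=\lceil V^3\rceil$. This proves the first bound in~\eqref{eq:block}.
\end{proof}

\subsection{Iteration}
\begin{lemma}\label{lem:poles}
There are an integer $Q\in[J^{15},J^C]$, a set of integers $F\subset[1,n/\Lambda]$ containing no multiple of $Q$, and families $\mathcal I_0,\mathcal I_1$ of at most $J^C$ closed intervals in $\{x\in\R/\Z:\delta(x)\le Q^{-4}\}$, where $\delta(x):=\dist(x,Q^{-1}\Z)$, with the following properties.
\begin{enumerate}
\item[(i)] $|f_F(x)|\le Q/\delta(x)$ for all $x$.
\item[(ii)] If $\delta(x)\le Q^{-4}$ and $x$ lies in none of these intervals, then
$$
|f_F(x)|\ge\frac1{Q\delta(x)}+\frac J{\|x\|}.
$$
\item[(iii)] The intervals in $\mathcal I_0$ have length at most $2\Lambda^2/n$.
\item[(iv)] On each $I\in\mathcal I_1$ we have $\|x\|\ge1/(2Q)$ and $|f_F-g_I|\le Q^2$, where $g_I$ is a subsum of $f_F$ with $|I|\deg g_I\le2\Lambda^2$.
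\end{enumerate}
\end{lemma}
\begin{proof}
Let $L:=1/\eps-2$ and $n_i:=n/\Lambda^{i+1}$, so that $n_{L-1}=\Lambda^2$. Start with $a_0:=J^2$ and $Q_0:=1$. For $i=0,\dots,L-1$ apply Lemma~\ref{lem:block} with $a=a_i$ and $m=m_i:=n_i/Q_i$. This gives $q_i$, $F_i$, $s_i$, and we put
$$
Q_{i+1}:=Q_iq_i,\qquad a_{i+1}:=10q_i.
$$
As $L$ is fixed, all $a_i$ and $Q_i$ are at most $J^C$. Let $Q:=Q_L$ and $F:=\bigcup_iQ_iF_i$. The union is disjoint and contains no multiple of $Q$, because the elements of $Q_iF_i$ are divisible by $Q_i$ but not by $Q_{i+1}$.

Put $\delta_i(x):=\dist(x,Q_i^{-1}\Z)$ and $\alpha_i:=a_i/Q_i$. Thus $\alpha_0=J^2$ and $\alpha_i=10/Q_{i-1}$ for $i\ge1$. By~\eqref{eq:block}, $f_{F_i}(Q_ix)=u_i(x)+v_i(x)$ with $u_i(x)=s_i^{[m_i]}(Q_ix)$ and
\begin{equation}\label{eq:uv}
|u_i(x)|\le\frac{CJ\alpha_i}{\delta_i(x)},\qquad|v_i(x)|\le\frac2{Q_i\delta_{i+1}(x)}.
\end{equation}
Summing over $i$ gives (i).

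Now let $x=\zeta+t$ with $\zeta\in Q^{-1}\Z$ and $|t|\le Q^{-4}$. Let $d$ be the least index with $Q_d\zeta\in\Z$. Then $\delta_i(x)=|t|$ for $i\ge d$, and $\delta_i(x)\ge1/(2Q)$ for $i<d$. So the absolute values of the $u_i$ with $i<d$ and of the $v_i$ with $i<d-1$ add up to at most $Q^2$.

If $d<L$, call $x$ exceptional when $Q_dx$ is within $\Lambda/m_d$ of a jump of $s_d$. Near $\zeta$ such points form at most $J^C$ intervals of length at most $2\Lambda/n_d$. If $d=L$, call the whole interval $|t|\le Q^{-4}$ exceptional. Put the intervals with $d=0$ into $\mathcal I_0$ and the others into $\mathcal I_1$. Then (iii) is clear, and (iv) holds with $g_I(x):=\sum_{i\ge d-1}f_{F_i}(Q_ix)$, whose degree is at most $n_{d-1}$.

If $x$ is not exceptional, then $|u_d(x)|\ge\alpha_d/|t|-1$. For $d\ge1$, \eqref{eq:uv} gives
$$
|f_F(x)|\ge\Bigl(\frac{10}{Q_{d-1}}-\frac2{Q_{d-1}}-\frac{CJ}{Q_d}\Bigr)\frac1{|t|}-Q^2-1\ge\frac6{Q|t|}.
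$$
Here $J/\|x\|\le2JQ\le1/(Q|t|)$, so (ii) holds. For $d=0$ we get $|f_F(x)|\ge(J^2-CJ)/|t|-1$, and (ii) holds again.
\end{proof}

\section{A cosine sum which is large on most of the circle}
Keep $Q$ from Lemma~\ref{lem:poles} and set
$$
\beta:=Q^{-2},\qquad\Omega:=Q^6,\qquad D:=\lceil30\log_2Q\rceil,\qquad p:=(16Q^2n^\kappa)^{2/D}.
$$
Since $D$ is of order $\log J$, we have $p=n^{o(1)}$, while $p$ exceeds every fixed power of $J$. By the prime number theorem for progressions there are distinct primes $p_1,\dots,p_D\in[p,2p]$, all congruent to $1$ modulo $4$. Put
$$
P:=p_1\cdots p_D,\qquad K:=\frac{\beta\sqrt P}{16},\qquad m:=\Omega P=256\,Q^{10}K^2.
$$
Then $n^\kappa\le K\le J^Cn^\kappa$.

\begin{lemma}\label{lem:flat}
There are a set of integers $H\subset[1,m]$ and a union $U\subset\R/\Z$ of at most $Q^{-49}m$ intervals $[j/m,(j+1)/m]$ such that
\begin{enumerate}
\item[(i)] $|f_H(y)|\le10K$ if $y\notin U$;
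\item[(ii)] $|f_H(y)|\ge4K$ if $y\notin U$ and $\|Py-\frac12\|\ge4/\Omega$;
\item[(iii)] $|f_H(y)|\le1/(Q|y|)+K^{4/3}$ if $|y|\le QK^{-3/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Definition of $H$.} For $1\le k\le m$ let
$$
w(k):=\frac{\sin(\pi k/P)}{\pi k/P}\Bigl(1-\frac km\Bigr).
$$
For $\omega\in\{-1,1\}^D$ let $\tau(\omega)\in\{j2^{1-D}:0\le j<2^{D-1}\}$ be the number whose binary digits are $(1+\omega_l)/2$, $l<D$. Define
$$
b_k(\omega):=\mathbf 1\{2\beta w(k)\,\omega_1\cdots\omega_D>\tau(\omega)\}=\sum_{T\subset[D]}c_T(k)\prod_{l\in T}\omega_l,
$$
where $[D]=\{1,\dots,D\}$ and the right side is the Walsh expansion. Put $c_T(k):=0$ outside $[1,m]$. Let $H$ be the set of $k\in[1,m]$ coprime to $P$ for which $b_k$ equals $1$ at the vector of Legendre symbols $\omega_l=(\frac k{p_l})$. Then
$$
f_H=\sum_T\RE h_T,\qquad h_T(y):=\sum_kc_T(k)\chi_T(k)e(ky),
$$
where $\chi_T(k):=\mathbf 1\{\gcd(k,P)=1\}\prod_{l\in T}(\frac k{p_l})$.

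For uniform $\omega$, the product $\omega_1\cdots\omega_D$ is independent of $\tau(\omega)$. Therefore
\begin{equation}\label{eq:top}
|c_{[D]}(k)-\beta w(k)|\le2^{-D}.
\end{equation}
On each range $jP\le k\le(j+1)P$ the sequence $w$ has constant sign, and $|w|$ is log-concave and at most $\min(1,1/j)$. So for every $\omega$ the sequence $b_k(\omega)$ increases up to the maximum point of $|w|$ and then decreases. Its mean at that point is at most $\beta\min(1,1/j)+2^{-D}$. Hence, for all $T$,
\begin{equation}\label{eq:TV}
\TV(c_T)\le C(\beta\log\Omega+\Omega2^{-D})\le1/Q.
\end{equation}

\textit{The terms $T\ne[D]$.} Write $\chi_T(k)=\sum_\zeta\gamma_T(\zeta)e(-k\zeta)$, summed over $\zeta\in P^{-1}\Z/\Z$. By the Chinese remainder theorem, $\gamma_T(\zeta)$ is a product of one factor for each prime. Let $d$ be the reduced denominator of $\zeta$. If $p_l\mid d$, the factor is a normalized Gauss sum of modulus $p_l^{-1/2}$ when $l\in T$, and has modulus $p_l^{-1}$ otherwise. If $p_l\nmid d$, it is $0$ when $l\in T$, and at most $1$ otherwise. Thus $|\gamma_T(\zeta)|\le d^{-1/2}$, and $|\gamma_T(\zeta)|\le(Pp)^{-1/2}$ if $d=P$ and $T\ne[D]$. By~\eqref{eq:abel} and~\eqref{eq:TV},
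\begin{equation}\label{eq:hT}
|h_T(y)|\le\sum_\zeta|\gamma_T(\zeta)|\min\Bigl(m,\frac1{Q\|y-\zeta\|}\Bigr).
\end{equation}
Over the $\zeta$ with denominator $d$, the minima add up to at most $CdJ$ plus the one belonging to the $\zeta$ nearest to $y$.

Let $U_0$ be the set of $y$ with $\|dy\|\le p^{-1/4}$ for some proper divisor $d$ of $P$. If $y\notin U_0$ and $T\ne[D]$, a denominator $d\le P/p$ contributes at most $\sqrt d\,(CJ+p^{1/4})$ to~\eqref{eq:hT}. The denominator $P$ contributes at most $(Pp)^{-1/2}(CPJ+m)$. Therefore
\begin{equation}\label{eq:junk}
\sum_{T\ne[D]}|h_T(y)|\le C4^D\sqrt P\,p^{-1/4}\le K\qquad(y\notin U_0).
\end{equation}
The set $U_0$ has measure at most $2^{D+1}p^{-1/4}$ and consists of at most $2^DP/p$ arcs. So it meets at most $Q^{-50}m$ of the intervals $[j/m,(j+1)/m]$.

\textit{The term $T=[D]$.} The Jacobi symbol $\chi:=\chi_{[D]}$ is an even primitive character with Gauss sum $\sqrt P$. Let $u(y):=\chi(a)$ for $|y-a/P|<1/(2P)$. Then $\hat u(0)=0$ and
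$$
\hat u(k)=\frac{\chi(k)}{\sqrt P}\cdot\frac{\sin(\pi k/P)}{\pi k/P}.
$$
With $\mathcal F_m$ the Fej\'er kernel, \eqref{eq:top} gives
$$
\RE h_{[D]}=8K\,(u*\mathcal F_m)+g,\qquad\deg g\le m,\qquad\|g\|_2^2\le4^{-D}m.
$$
Summing over the intervals $I=[j/m,(j+1)/m]$, we have
$$
\sum_I\sup_I|g|^2\le m\|g\|_2^2+2\|g\|_2\|g'\|_2\le C4^{-D}m^2.
$$
So $|g|\le K$ on all but $CQ^{-50}m$ of them. Let $U$ be the union of these exceptions and of the intervals meeting $U_0$. As $|u*\mathcal F_m|\le1$, (i) follows from~\eqref{eq:junk}.

If $u$ vanishes near $y$, then $\|(P/p_l)y\|\le1/(2p_l)$ for some $l$, so $y\in U_0$. In the situation of (ii) we thus have $|u(y)|=1$, and $y$ is at distance at least $4/m$ from the jumps of $u$. Since $\mathcal F_m(v)\le1/(4m\|v\|^2)$, this gives $|u*\mathcal F_m(y)|\ge3/4$, and (ii) follows.

\textit{Proof of} (iii). We use~\eqref{eq:hT} for all $T$. The point $\zeta=0$ occurs only for $T=\emptyset$ and contributes at most $1/(Q|y|)$. A denominator $1<d\le1/(2|y|)$ contributes at most $C\sqrt d\,J$, because all its fractions are at distance at least $1/(2d)$ from $y$. A larger denominator contributes at most $C\sqrt d\,J+m\sqrt{2|y|}$. The total over all $T$ and all $d>1$ is at most $J^CK^{5/4}\le K^{4/3}$.
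\end{proof}

\section{Removing the small values}\label{sec:repair}
Put
$$
h(x):=f_H(Qx),\qquad\Phi:=f_F+h.
$$
Since $F$ contains no multiple of $Q$, we have $\Phi=f_{F\cup QH}$. To avoid collisions, the correction will use the frequencies $\mathcal K:=\{\frac12,\frac32,\dots\}$, and all frequencies will be doubled at the end.

\subsection{Step functions with small coefficients}
Call $s$ \emph{admissible} if it is even and $s(x+1)=-s(x)$. Such a function is determined by its values on $(0,1/2)$. Its Fourier series is $\sum_{k\in\mathcal K}\sigma(k)\cos(2\pi kx)$, where $\sigma(k)=4\int_0^{1/2}s(x)\cos(2\pi kx)\,dx$. Let
$$
\rho_k:=\beta\min(1,K^2/k).
$$

\begin{lemma}\label{lem:signs}
Let $I$ run over disjoint subintervals of $[0,1/2]$ with heights $\lambda_I\ge K$, and suppose that
\begin{equation}\label{eq:cost}
W:=\sum_I\lambda_I^2\bigl(|I|+K^{-2}\bigr)\le K^2Q^{-5}.
\end{equation}
Then there is an admissible step function $s$, with at most $CK^2$ jumps per period, such that $|s|=\lambda_I$ a.e.\ on each $I$, $s=0$ on the rest of $[0,1/2]$, and $|\sigma(k)|\le\rho_k$ for all $k\in\mathcal K$ with $k\le n$.
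\end{lemma}
\begin{proof}
Cut each $I$ into at most $1+K^2|I|$ pieces of length at most $K^{-2}$. There are at most $W\le K^2$ pieces. Give them independent random signs. A piece of $I$ contributes at most $4\lambda_I\rho_k/(\beta K^2)$ to $\sigma(k)$. The squares of these bounds add up to at most $16\rho_k^2W/(\beta^2K^2)\le16\rho_k^2/Q$. By Hoeffding's inequality, $\Prob(|\sigma(k)|>\rho_k)\le2e^{-Q/32}$. Since $Q\ge J^{15}$, a union bound applies.
\end{proof}

The main term of $h$ changes sign too often for Lemma~\ref{lem:signs} to be applied directly, but it does so on a lattice. Let $R:=p_1$, an odd prime larger than $Q$. Consider the set of $y\in[0,1/2]$ with $\|(QP/R)y-\frac12\|\le4/\Omega$, and give its components the height $14K$. Then
$$
W\le CK^2\bigl(\Omega^{-1}+Q^5/R\bigr)\le K^2Q^{-5}.
$$
Let $s_0$ be the function from Lemma~\ref{lem:signs}, and put $s_1(x):=s_0(Rx)$. This is admissible, and almost everywhere
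\begin{equation}\label{eq:s1}
|s_1(x)|=14K\cdot\mathbf 1\bigl\{\|PQx-\tfrac12\|\le4/\Omega\bigr\}.
\end{equation}

To make the coefficients of the correction non-negative we shall add
$$
\rho(x):=r(x)+r(Rx),\qquad r(x):=\sum_{k\in\mathcal K,\ k\le X}\rho_k\cos(2\pi kx),\qquad X:=n/\Lambda.
$$
The sequence $\rho_k$ decreases, while $k\rho_k$ increases and is at most $\beta K^2$. So~\eqref{eq:abel} gives $|r(x)|\le C\beta/\|x\|$ and $|r'(x)|\le CK^2\min(n,1/\|x\|)$. Hence
\begin{equation}\label{eq:rho}
|\rho(x)|\le\frac{C\beta}{\|x\|}+\frac{C\beta}{\|Rx\|},\qquad\int_0^1|\rho'|\le CRK^2J.
\end{equation}

\subsection{The correction}
\begin{lemma}\label{lem:repair}
There is a step function $s_2$, obtained from Lemma~\ref{lem:signs} and bounded by $n^3$, such that for both signs and almost all $x\in[0,1/2]$ outside the intervals of $\mathcal I_0$,
\begin{equation}\label{eq:goal}
\bigl|\Phi(x)\pm(\rho+s_1+s_2)(x)\bigr|\ge2K+\frac J{\|x\|}.
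\end{equation}
\end{lemma}
\begin{proof}
Put $t_0:=K^{-3/2}$ and
$$
\mathcal B:=\bigl\{x\in[0,1/2]:Qx\in U\text{ or }\dist(x,(QR)^{-1}\Z)\le Q/K\bigr\}.
$$
This set has measure at most $2Q^{-49}$ and at most $K^2Q^{-37}$ components. We treat four regions. In each of them we prescribe $|s_2|$ so that~\eqref{eq:goal} holds whatever the sign of $s_2$ is, and we bound the contribution to $W$.

\textit{Region 1: $x\notin\mathcal B$.} Take $s_2=0$. Here $|f_F|\le K$, $|\rho|\le K/2$ and $J/\|x\|\le K/2$. By Lemma~\ref{lem:flat} and~\eqref{eq:s1}, $|h\pm s_1|\ge4K$. This gives~\eqref{eq:goal}.

\textit{Region 2: $x\in\mathcal B$ and $\delta(x)\ge t_0$.} Denote this set by $\mathcal B'$ and let $E(x):=K+Q/\delta(x)$. Cut the components of $\mathcal B'$ at the points where $\delta(x)=2^jt_0\le2Q/K$, $j\ge0$. On each resulting piece, $E$ varies by a factor of at most $2$. Cut each piece further into consecutive intervals $I$ with $\int_I(|h'|+|\rho'|)=E_I$, where $E_I$ is the minimum of $E$ on the piece. The last interval of a piece may have a smaller integral.

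Fix $x_I\in I$ and put $v_\pm:=h(x_I)\pm\rho(x_I)$. By Lemma~\ref{lem:poles}(i), on $I$ we have
$$
|\Phi\pm(\rho+s_1)-v_\pm|\le E_I+2E_I+14K\le17E_I.
$$
One of the numbers $0$, $50E_I$, $100E_I$ is at distance at least $25E_I$ from both $|v_+|$ and $|v_-|$. Take it as the value of $|s_2|$ on $I$. The left side of~\eqref{eq:goal} is then at least $8E_I\ge4E(x)$, which suffices.

To bound the contribution to $W$, note first that
$$
\sum_IE_I^2|I|\le\int_{\mathcal B'}E^2\le2K^2|\mathcal B|+CQ^3/t_0\le CK^2Q^{-49}.
$$
The set $\{\delta\le Q/K\}\cap[0,1/2]$ lies in $\mathcal B$, so each dyadic range of $\delta$ below $Q/K$ gives $O(Q)$ pieces. The other pieces have $E\le3K$, and there are at most $CK^2Q^{-37}$ of them. Hence the last intervals of the pieces contribute at most $C(Q^3K^3+K^4Q^{-37})$ to $\sum_IE_I^2$. Since $\|h'\|_2\le2\pi Qm^{3/2}\le CQ^{16}K^3$, the Cauchy--Schwarz inequality and~\eqref{eq:rho} bound the contribution of the remaining intervals by
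$$
\int_{\mathcal B'}E\,(|h'|+|\rho'|)\le CKQ^{-49/2}\cdot Q^{16}K^3+CQK^{3/2}\cdot RK^2J\le K^4Q^{-8}.
$$
So Region 2 contributes at most $CK^2Q^{-8}$ to $W$.

\textit{Region 3: $\delta(x)<t_0$, outside the intervals of $\mathcal I_1$.} Take $s_2=0$. Write $x=\zeta+t$ with $\zeta\in Q^{-1}\Z$ and $|t|=\delta(x)$. If $\zeta\in\Z$, then $\|Rx\|=R|t|$. Otherwise $\|Rx\|\ge1/Q-Rt_0\ge1/(2Q)$, because $R$ is coprime to $Q$. By~\eqref{eq:rho} and Lemma~\ref{lem:flat}(iii),
$$
|h|+|\rho|+|s_1|+2K\le\frac C{Q^2|t|}+K^{4/3}+16K\le\frac1{Q|t|}.
$$
Now Lemma~\ref{lem:poles}(ii) gives~\eqref{eq:goal}.

\textit{Region 4: $\delta(x)<t_0$, inside the intervals of $\mathcal I_1$.} Split this region into at most $J^C$ disjoint intervals $I$, each contained in a member of $\mathcal I_1$. Let $g$ be the sum of $h$ and the polynomial from Lemma~\ref{lem:poles}(iv). Then
$$
|I|\deg g\le2\Lambda^2+2t_0Qm\le K.
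$$
On $I$ both $\|x\|$ and $\|Rx\|$ are at least $1/(2Q)$. So $|\Phi-g|+|\rho|+|s_1|\le15K$ and $J/\|x\|\le K$. Fix $x_I\in I$ and choose $\ell\in[20K,21K]$ with $|g(x_I)\pm\ell|\ge1$ for both signs. By Lemma~\ref{lem:tools}(b), the set $\{x\in I:|g(x)|\le\ell\}$ has at most $CK$ components. Take $|s_2|=40K$ on them and $s_2=0$ on the rest of $I$. The left side of~\eqref{eq:goal} is then at least $4K$. The contribution to $W$ is at most $J^CK^2(t_0+K^{-1})\le J^CK$.

Altogether~\eqref{eq:cost} holds for the intervals on which $s_2\ne0$, and Lemma~\ref{lem:signs} provides $s_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
By Lemma~\ref{lem:signs},
$$
\rho(x)+s_0^{[X]}(Rx)+s_2^{[X]}(x)=\sum_{k\in\mathcal K,\ k\le RX}\pi_k\cos(2\pi kx)
$$
with $0\le\pi_k\le4\beta$ and $\sum\pi_k\le C\beta K^2J$. By Lemma~\ref{lem:tools}(c), there is a set $S\subset\mathcal K\cap(0,RX]$ such that $f_S$ differs from this sum by at most $CKJ/Q+CJ\le K/2$ everywhere.

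Remove from $\R/2\Z$ the points within $\Lambda/X=\Lambda^2/n$ of a jump of $s_1$ or $s_2$. Also remove the intervals of $\mathcal I_0$ together with their reflections and integer translates. The removed set is covered by $CRK^2\Lambda^2\le n^{2\kappa+3\eps}$ intervals of length $1/n$. At the remaining points Lemma~\ref{lem:tools}(a) gives $|f_S-\rho-s_1-s_2|\le K$. At those which lie in $[0,1/2]$, \eqref{eq:goal} holds by continuity.

The function $\Phi$ is even and $1$-periodic, and $f_S$ is admissible. Hence $(\Phi+f_S)(1-x)=(\Phi-f_S)(x)$. The two signs in~\eqref{eq:goal} therefore give
$$
|\Phi(x)+f_S(x)|\ge K+J/\|x\|
$$
at all remaining points of $\R/2\Z$. Let $G:=2(F\cup QH\cup S)$. Then $f_G(x)=(\Phi+f_S)(2x)$ and $\max G\le2\max(RX,Qm)\le n^{1-\eps/2}$. Since $K\ge n^\kappa$ and $\|2x\|\le2\|x\|$, the theorem follows.
\end{proof}

\section{Proof of the main results}
\subsection{From one set to many}
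\begin{lemma}\label{lem:many}
In the setting of Theorem~\ref{thm:core}, there are at least $\exp(n^{2\kappa-\eps})$ sets of integers $G'\subset[1,n]$ with $|f_{G'}(x)|\ge J/(4\|x\|)$ for all $x\notin\mathcal E$.
\end{lemma}
\begin{proof}
Let $S$ contain each integer of $(n/2,n]$ independently with probability $\gamma:=n^{2\kappa-\eps-1}$. By Lemma~\ref{lem:tools}(c), \eqref{eq:abel} and Chebyshev's inequality, with probability at least $1/2$ we have $|S|\ge\gamma n/4$ and $|f_S(x)|\le n^\kappa+\gamma/\|x\|$ for all $x$. Every such $S$ gives a suitable set $G'=G\cup S$. Each of them has probability at most $\gamma^{\gamma n/4}$, so there are at least $\frac12\gamma^{-\gamma n/4}\ge e^{\gamma n}$ of them.
\end{proof}

We shall use the following consequence of Lemma~\ref{lem:tools}(b), applied to each component of $\mathcal E$. If a trigonometric polynomial of degree $O(n)$ with bounded coefficients has modulus at least $1$ outside $\mathcal E$, then it has at most
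\begin{equation}\label{eq:count}
CJn^{2\kappa+3\eps}=o(n^{2\kappa+4\eps})
\end{equation}
roots in a period. Given $\theta\in(0,1)$, we take $\eps$ small with $1/\eps\in\N$ and define $\kappa$ by $2\kappa+4\eps=\theta$.

\subsection{Conclusion}
Write $f(x):=\sqrt n\,X_n(2\pi x)$. Its Fourier coefficients are $c_{\pm k}=(A_k\mp iB_k)/2$.

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
If $N_n\le z$, then $\|f\|_1\le r:=CJ\sqrt z$ by Lemma~\ref{lem:L1}. Apply Lemma~\ref{lem:net} with $\eta=1/4$ and $T=\lceil Cr^2J\rceil$, so that no coordinate is exceptional. The vector $v$ then determines all the signs. Hence at most $(4n+3)^T\le\exp(CzJ^4)$ choices of signs have $N_n\le z$. Take $z=n^\theta$.

Conversely, let $G'$ be as in Lemma~\ref{lem:many}. Put $A_k=-1$ for $k\in G'$ and let all other coefficients be $1$. By~\eqref{eq:abel}, $|f+2f_{G'}|\le1/\|x\|$. So $|f|\ge1$ outside $\mathcal E$, and $N_n\le n^\theta$ by~\eqref{eq:count}. This gives at least $\exp(n^{\theta-5\eps})$ choices of signs, and $\eps$ is arbitrarily small.
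\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $M:=\lceil\sqrt{nz_n}\,\rceil$ and $w_k:=\mathbf 1\{k\le M\}+z_n/M$. Then $w_k\le2$ and $\sum_{k\le n}w_k=o(n)$. On the event $N_n\le z_n$, \eqref{eq:L1} gives
$$
\|f\|_1^2\le Y:=\sum_{k=1}^nw_k(A_k^2+B_k^2).
$$
By Jensen's inequality, $\E e^{\lambda Y}\le(\E e^{2\lambda A_1^2})^{\sum w_k}=e^{o(n)}$ for every $\lambda>0$. So $\Prob(Y>\gamma n)^{1/n}\to0$ for every $\gamma>0$.

Fix $\eta\in(0,1/4)$ and let $p(\eta)$ be the largest mass that the law of $A_1$ gives to a closed interval of length $4\eta$. Apply Lemma~\ref{lem:net} with $r^2=\gamma n$ and $T=\lceil C_\eta\gamma n\rceil$, where $C_\eta$ is so large that at most $\eta n$ coordinates are exceptional. For each other $k$, the vector $v$ confines $A_k$ and $B_k$ to intervals of length $4\eta$. Hence
$$
\Prob(\|f\|_1^2\le\gamma n)\le\binom{4n+2+T}T\binom n{\lfloor\eta n\rfloor}p(\eta)^{2(1-\eta)n}.
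$$
Take the $2n$-th root and let $n\to\infty$, then $\gamma\to0$, then $\eta\to0$. Since $p(\eta)\to p_*$, the upper limit in the theorem is at most $p_*$.

For the lower limit we may assume that $p_*=\Prob(A_1=a)>0$ and $\theta<1$. As $A_1$ is not constant, there are $c>0$ and numbers $b_n$ with $c\le|b_n-a|\le C$ and $\Prob(|A_1-b_n|\le1/n)\ge c/n$. Take $G$ from Theorem~\ref{thm:core}. Consider the event that $|A_k-b_n|\le1/n$ for $k\in G$ and that all other coefficients equal $a$. Its probability is at least $p_*^{2n}(c/n)^{|G|}=p_*^{2n}e^{-o(n)}$. On this event
$$
|f-(b_n-a)f_G|\le|a|/\|x\|+1.
$$
So $|f|\ge1$ outside $\mathcal E$, and $N_n\le z_n$ by~\eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:littlewood}]
The roots on the unit circle correspond to the roots in $[0,1)$ of the real function
$$
g(x):=\sum_{j=0}^da_je\bigl((j-d/2)x\bigr).
$$
The upper bound follows as in the proof of Theorem~\ref{thm:signs}, applied to $g(2x)$.

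For the lower bound let $n:=\lfloor d/5\rfloor$ and take $G'$ from Lemma~\ref{lem:many}. Start with all $a_j=1$, which gives $|g(x)|\le1/(2\|x\|)$. If $d$ is even, change the signs at the frequencies $\pm k$, $k\in G'$. This subtracts $4f_{G'}(x)$. If $d$ is odd, change them at the frequencies $\pm2k\pm\frac12$, $k\in G'$. This subtracts $8\cos(\pi x)f_{G'}(2x)$, and we note that
$$
\frac{|\cos(\pi x)|}{\|2x\|}\ge\frac1{4\|x\|}.
$$
Thus $|g(x)|\ge1$ for $x\notin\mathcal E$ in the first case and for $2x\notin\mathcal E$ in the second. As in~\eqref{eq:count}, $g$ has at most $d^\theta$ roots in $[0,1)$. Different sets $G'$ give different polynomials, so there are at least $\exp(n^{\theta-5\eps})$ of them.
\end{proof}

\begin{thebibliography}{BBMST}
\bibitem[BBMST]{BBMST} P. Balister, B. Bollob\'as, R. Morris, J. Sahasrabudhe and M. Tiba, Flat Littlewood polynomials exist, \emph{Ann. of Math.} 192 (2020).
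\bibitem[BCP]{BCP} V. Bally, L. Caramellino and G. Poly, Non universality for the variance of the number of real roots of random trigonometric polynomials, \emph{Probab. Theory Related Fields} 174 (2019).
\bibitem[Be1]{Be1} B. Bedert, On the zeros of reciprocal Littlewood polynomials, arXiv:2312.04454.
\bibitem[Be2]{Be2} B. Bedert, An improved lower bound for a problem of Littlewood on the zeros of cosine polynomials, arXiv:2407.16075.
\bibitem[BEFL]{BEFL} P. Borwein, T. Erd\'elyi, R. Ferguson and R. Lockhart, On the zeros of cosine polynomials: solution to a problem of Littlewood, \emph{Ann. of Math.} 167 (2008).
\bibitem[BEL]{BEL} P. Borwein, T. Erd\'elyi and F. Littmann, Polynomials with coefficients from a finite set, \emph{Trans. Amer. Math. Soc.} 360 (2008).
\bibitem[DNN]{DNN} Y. Do, H. H. Nguyen and O. Nguyen, Random trigonometric polynomials: universality and non-universality of the variance for the number of real roots, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022).
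\bibitem[Du]{Du} J. E. A. Dunnage, The number of real zeros of a random trigonometric polynomial, \emph{Proc. London Math. Soc.} 16 (1966).
\bibitem[Fl]{Fl} H. Flasche, Expected number of real roots of random trigonometric polynomials, \emph{Stochastic Process. Appl.} 127 (2017).
\bibitem[JS]{JS} T. Ju\v skevi\v cius and J. Sahasrabudhe, Cosine polynomials with few zeros, \emph{Bull. London Math. Soc.} 53 (2021).
\bibitem[Ko]{Ko} S. V. Konyagin, On zeros of sums of cosines, \emph{Math. Notes} 108 (2020).
\bibitem[Li]{Li} J. E. Littlewood, \emph{Some Problems in Real and Complex Analysis}, Heath, Lexington, 1968.
\bibitem[NZ]{NZ} H. H. Nguyen and O. Zeitouni, Exponential concentration for the number of roots of random trigonometric polynomials, arXiv:1912.12051.
\bibitem[Pi]{Pi} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, \emph{S\'eminaire d'Analyse Fonctionnelle} 1980--1981, \'Ecole Polytechnique.
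\bibitem[Sa]{Sa} J. Sahasrabudhe, Counting zeros of cosine polynomials: on a problem of Littlewood, \emph{Adv. Math.} 343 (2019).
\end{thebibliography}
\end{document}
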